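\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SO}{SO}

\title{Siegel's theorem on sums of squares in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By a theorem of Siegel, four squares suffice to write any sum of squares in a number field. For fields of transcendence degree $n\geq2$ over $\QQ$, Colliot-Th\'el\`ene and Jannsen obtained the bound $2^{n+1}$. We show that $2n+7$ squares suffice. In particular, a non-negative polynomial in $n$ variables over $\QQ$ is a sum of $2n+7$ squares of rational functions over $\QQ$, and the Pythagoras number of $\QQ(X_1,\dots,X_n)$ grows linearly in $n$.
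\end{abstract}
\maketitle

\section{Introduction}

Since Euler and Lagrange it has been known that every positive rational number is a sum of four squares. For an arbitrary field $F$, the corresponding invariant is the {\bf Pythagoras number} $\pi(F)$, the least $m$ such that every sum of squares in $F$ is a sum of $m$ squares. Siegel \cite{Sie21} showed that the bound for $\QQ$ persists in all finite extensions:

\begin{theorem}[Siegel]\label{thm:siegel}
Every number field has Pythagoras number at most $4$.
\end{theorem}

Anscombe, Dittmann and Fehm \cite{ADF20} proved a $p$-adic counterpart of this uniformity, and asked what becomes of their invariant when variables are adjoined to $\QQ$. We study the classical problem on which their question is modelled: how fast does $\pi(F)$ grow with the transcendence degree $n$ of $F$ over $\QQ$? By Artin's theorem \cite{Art27}, this includes the quantitative form of Hilbert's 17th problem with rational coefficients.

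For $n=1$ the optimal bound is $5$. This is due to Pourchet \cite{Pou71} for rational function fields and, after work of Colliot-Th\'el\`ene and of Pop \cite{Pop23}, to Benoist \cite{Ben25} in general. For $n\geq2$ the best bound in the literature is $2^{n+1}$. It is due to Colliot-Th\'el\`ene and Jannsen \cite{CTJ91,Jan16}, rests on the Milnor conjectures and a cohomological Hasse principle, and is the arithmetic counterpart of Pfister's bound $2^n$ over $\RR$ \cite{Pfi67}. In the other direction, a theorem of Cassels \cite{Cas64} gives $\pi(\QQ(X_1,\dots,X_n))\geq n+4$. Our main result is that the growth is linear:

\begin{theorem}\label{thm:main.1}
If $F$ has transcendence degree $n$ over $\QQ$, then $\pi(F)\leq2n+7$.
\end{theorem}

We obtain this from Theorem \ref{thm:main.2}, which treats all totally positive definite forms over number fields. One consequence, Corollary \ref{cor:values}, is the existence of finitely generated fields whose Pythagoras number is neither of the form $2^j$ nor $2^j+1$.

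The proof uses no Galois cohomology. An identity with real coefficients may be defined only over a number field of even degree, from which it need not descend. We therefore work throughout with extensions of odd degree, to which Springer's theorem applies. In Sections \ref{sec:nash} and \ref{sec:simplex} we show that a certain form of dimension $2n+1$ represents algebraic functions that avoid the negative real axis over a simplex. The representations vary in families which contain a known rational point. In Section \ref{sec:approx} we construct such a function from a solution of the problem on a hyperplane section. In Section \ref{sec:main} we move from the rational point to a point of odd degree, which completes an induction on $n$ at the cost of two squares.

Approximating a real solution so that the error is positive is an idea from the case $n=1$ \cite{Pou71,Ben25}. Other borrowed ideas are indicated where they occur.

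\section{Preliminaries}

Throughout, $k$ is a number field with a fixed embedding into $\RR$, and real and complex points refer to this embedding. A {\bf variety} is a reduced separated $k$-scheme of finite type. Quadratic forms are non-degenerate.

\subsection{Quadratic forms}
We write $D_L(\varphi)$ for the set of values, including $0$, of a form $\varphi$ over a field $L\supseteq k$. For $d\in k_{>0}$ we put $N_d=\langle1,d\rangle$. The non-zero elements of $D_L(N_d)$ form a group, and an isotropic form represents everything. See \cite{Lam05} for background.

\begin{lemma}\label{lem:forms}
Let $\varphi$ be a form over $L$.
\begin{enumerate}
\item[(i)] If $L'/L$ has odd degree, then $D_{L'}(\varphi)\cap L=D_L(\varphi)$, and $\varphi$ is isotropic over $L'$ only if it is so over $L$.
\item[(ii)] If $\mathcal{O}\supseteq L$ is a valuation ring of a field $E$, with residue field $L'$, then the residues of elements of $\mathcal{O}\cap D_E(\varphi)$ lie in $D_{L'}(\varphi)$.
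\item[(iii)] If $-d$ is a square in a finite \'etale $L$-algebra $E$, then all norms from $E$ lie in $D_L(N_d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is Springer's theorem. In (ii), either $\varphi$ is isotropic over $L'$, or every vector with value in $\mathcal{O}$ has entries in $\mathcal{O}$. In (iii), either $N_d$ is isotropic over $L$, or the norm factors through the field $L(\sqrt{-d})$.
\end{proof}

\subsection{Approximation and general position}
A complex-valued function $g$ on a space with an involution $\xi\mapsto\bar\xi$ is {\bf equivariant} if $g(\bar\xi)=\overline{g(\xi)}$.

\begin{lemma}\label{lem:bishop}
Let $\mathcal{A}$ be a unital $k$-algebra of continuous equivariant functions on a compact Hausdorff space, and let $\mathcal{I}\subseteq\mathcal{A}$ be an ideal. Suppose that $\mathcal{A}$ separates points and contains real-valued functions whose common level sets are finite. Then every continuous equivariant function vanishing on the zero set of $\mathcal{I}$ is a uniform limit of elements of $\mathcal{I}$.
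\end{lemma}
\begin{proof}
By Bishop's theorem \cite[Theorem 5.7]{Rud91}, a continuous function lies in a closed function algebra if it does so on each maximal antisymmetric set. Here these sets are finite, so $\CC\mathcal{A}$ is dense in the algebra of all continuous functions. The closure of $\CC\mathcal{I}$ is thus a closed ideal, and is determined by its zero set. Finally, if $\sum\lambda_ig_i$ with $g_i\in\mathcal{I}$ approximates an equivariant function, then so does $\sum\operatorname{Re}(\lambda_i)g_i$, and $k$ is dense in $\RR$.
\end{proof}

We will often use the following dimension count for semialgebraic sets, cf.~\cite{BCR98}. If each point of a set of dimension $e$ imposes at least $c$ conditions on a parameter, then a general parameter satisfies them only on a subset of dimension at most $e-c$. Our parameters range over affine spaces, Grassmannians and special orthogonal groups, so general parameters can be taken $k$-rational. We also recall that a morphism of affine varieties which is proper on complex points is finite.

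\section{Nash neighbourhoods}\label{sec:nash}

\subsection{Marked varieties}
A {\bf marked variety} is a triple $(S,K,Z)$, where $S=\Spec A$ is smooth and irreducible, $K\subseteq S(\RR)$ is non-empty, compact and connected, and $Z\subseteq S$ is a closed subvariety all of whose connected components meet $K$. We write $I$ for the ideal of $Z$. A {\bf neighbourhood} of $(S,K,Z)$ is an \'etale morphism $S'\to S$, with $S'$ affine and irreducible, which is an isomorphism over $Z$, together with a continuous section $K\to S'(\RR)$. Then $S'$ is again marked, and its neighbourhoods are neighbourhoods of $S$. One may think of functions on $S'$ as Nash functions near $K$ which are rational along $Z$.

For the rest of this section we fix $(S,K,Z)$ and $d\in k_{>0}$. Unless stated otherwise, $S\times\Aff^m$ is marked by $K\times[0,1]^m$ and $Z\times\Aff^m$.

\begin{lemma}\label{lem:hensel}
Let $S'\to S$ be \'etale, with $S'$ affine. Given a continuous section over $K$ and a section over $Z$ which agree on $K\cap Z$, some open subset of $S'$ containing both is a neighbourhood.
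\end{lemma}
\begin{proof}
The section over $Z$ is open and closed in the preimage of $Z$. Choose a regular function $g_0$ which is $1$ on it and $0$ on the rest of that preimage, and let $g_1,\dots,g_r$ generate $I$. Invert $\sum g_i^2$ and take the connected component containing $K$. It contains the whole section over $Z$, by our assumption on $Z$.
\end{proof}

In particular, a neighbourhood of $S\times\Aff^m$ can be pulled back when $S$ is replaced by a neighbourhood. We do this without further comment.

\begin{lemma}\label{lem:enlarge}
Let $\tilde S$ be a neighbourhood of $S\times\Aff^m$ with respect to a closed set $Z'$, and let $c\in\{0,1\}^m$ satisfy $Z'\cap(S\times\{c\})=Z\times\{c\}$. After replacing $S$ by a neighbourhood and shrinking $\tilde S$, we may add $S\times\{c\}$ to $Z'$.
\end{lemma}
\begin{proof}
The restriction of $\tilde S$ to $S\times\{c\}$ yields a neighbourhood of $S$. Over it, $\tilde S$ has a tautological section along $S\times\{c\}$, which agrees with the section along $Z'$ on the intersection. Sections of a separated \'etale morphism glue over closed sets, so Lemma \ref{lem:hensel} applies.
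\end{proof}

A {\bf standard norm} is a polynomial $h\bar h$, where $h\in k(\sqrt{-d})[z]$ is monic with all roots in the open upper half plane. A monic $P\in A[z]$ is {\bf admissible} if it has no real root over any point of $K$ and is congruent modulo $I$ to a standard norm.

\begin{lemma}\label{lem:factor}
If $P$ is admissible, then over some neighbourhood $P=h_1^2+dh_2^2$, with polynomials $h_1,h_2$ generating the unit ideal.
\end{lemma}
\begin{proof}
The scheme of factorizations $P=h\bar h$, with $h=h_1+\sqrt{-d}\,h_2$ monic and coprime to $\bar h$, is affine and \'etale over $S$. The roots in the upper half plane give compatible sections over $K$ and $Z$.
\end{proof}

\subsection{Norms with two real zeros}
A monic $Q\in A[Y]$ of degree $m+1$ is {\bf separating} if $Q\equiv Y^m(Y-1)$ modulo $I$ and, over each point of $K$, it has one root with $|Y-1|<\frac14$ and $m$ roots with $|Y|<\frac14$. We put $Q^*(Y)=Y^{m+1}Q(1/Y)$. If $Q$ is the characteristic polynomial of $y$ and $\chi$ lies in the base field, then $Q^*(\chi)$ is the norm of $1-\chi y$.

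\begin{lemma}\label{lem:separating}
The function field of any neighbourhood $S'$ contains an element $y$ whose characteristic polynomial over $k(S)$ is separating.
\end{lemma}
\begin{proof}
By Zariski's main theorem, $S'$ is open in the normalization $\Spec B$ of $S$ in $k(S')$. The section over $Z$ is open and closed in the preimage of $Z$ in $\Spec B$, so its indicator function is induced by some $y_0\in B$. Likewise the section over $K$ is open and closed in the compact set of complex points of $\Spec B$ over $K$. By Lemma \ref{lem:bishop}, some $y\in y_0+IB$ differs from its indicator function by less than $\frac14$. As $A$ is normal, the characteristic polynomial of $y$ lies in $A[Y]$. Its roots over a geometric point are the values of $y$ on the fibre, an \'etale point being counted once.
\end{proof}

\begin{lemma}\label{lem:cutoff}
Let $Q\in A[z][Y]$ be separating over $S\times\Aff^1$, of degree $m+1$, and let $\eps>0$. There is $\chi=c(z)/(z^2+d)^e$, with $c\in k[z]$, vanishing at infinity to at least any prescribed order and with $\chi(0)=\chi(1)=1$, such that
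$$R:=(z^2+d)^{e(m+1)}Q^*(\chi)\in A[z]$$
has the following properties.
\begin{enumerate}
\item[(i)] $R$ is monic, and congruent modulo $I$ to $z(z-1)$ times a standard norm.
\item[(ii)] Over each point of $K$, $R$ has exactly two real roots. They are simple, and lie within $\eps$ of $0$ and $1$ respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
Shrink $\eps$ so that the condition on the roots of $Q$ holds over $K\times[-\eps,1+\eps]$. There the root $\eta$ near $1$ is real, and $|\partial\eta/\partial z|\leq\Lambda$ for some $\Lambda$. Take $M$ large, with $2M>\deg_zQ$. Choose $C\geq2d^{-M}$ such that all roots of $Q$ over $K\times\RR$ are bounded by $C(z^2+d)^M$. We require $\chi(0)=\chi(1)=1$ and:
\begin{itemize}
\item $|\chi|<2$ on $\RR$, and $\chi>\frac32$ on $[\eps,1-\eps]$;
\item $|\chi|(z^2+d)^M<C^{-1}$ on $\PP^1(\RR)\setminus(-\eps,1+\eps)$;
\item wherever $\frac23\leq\chi\leq\frac32$, the derivative $\chi'$ has the sign of $\frac12-z$, and $|\chi'|>2\Lambda$.
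\end{itemize}
A steep bump function satisfies these conditions, and the three listed ones are open in $(z^2+d)^M\chi\in C^1(\PP^1(\RR))$. The functions $g(z)/(z^2+d)^j$ with $\deg g\leq2j$ are the trigonometric polynomials on this circle. Hence there is a solution $\chi=c/(z^2+d)^e$ with $c\in\RR[z]$, $\deg c\leq2e-2M$ and $e\geq2M$.

The only real zeros of $1-\chi$ are the simple zeros $0$ and $1$. Therefore
$$(z^2+d)^e-c=z(z-1)(h_1^2+dh_2^2),$$
with $h_1,h_2\in\RR[z]$ such that $h_1+\sqrt{-d}\,h_2$ is monic of degree $e-1$ with roots in the upper half plane. The bound on $\deg c$ merely expresses the $2M-1$ highest non-leading coefficients of $h_1$ as polynomials over $k$ in the coefficients of $h_2$. So we can perturb $h_1,h_2$ into $k[z]$, retaining all conditions.

Now $Q^*(\chi)$ tends to $1$ at infinity and is congruent to $1-\chi$ modulo $I$, which gives (i). A real root of $R$ is a point where $1/\chi$ is a root of $Q$. This can happen only within $\eps$ of $0$ or $1$, and only for the root $\eta$. At such a point $\frac45<\chi<\frac43$, so $(\chi\eta)'$ is non-zero with the sign of $\frac12-z$. As $\chi\eta-1$ changes sign on both intervals, (ii) follows.
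\end{proof}

Note that if $Q(1)$ vanishes along $z=0$ or $z=1$, then so does $R$.

\subsection{Points of odd degree}
The next lemma is a version with parameters of Witt's theorem \cite{Wit34} that non-negative functions on real curves are sums of two squares.

\begin{lemma}\label{lem:witt}
Let $P\in A[\nu][z]$ be admissible over $S\times\Aff^1$. There is a neighbourhood $\Spec A_1$ of $S$ such that $\nu(\nu-1)\in D_L(N_d)$ for every field $L\supseteq A_1[\nu]$ in which $P$ has a root.
\end{lemma}
\begin{proof}
Lemma \ref{lem:factor} gives a neighbourhood $\tilde S$ of $S\times\Aff^1$ such that $-d$ is a square in every field containing $k(\tilde S)$ and a root of $P$. By Lemma \ref{lem:enlarge} we may add $S\times\{0,1\}$ to the closed set. Lemmas \ref{lem:separating} and \ref{lem:cutoff}, in the variable $\nu$, now give an element of $k(\tilde S)$ with norm $\nu(\nu-1)\delta(\nu)/(\nu^2+d)^j$, where $\delta\in A[\nu]$ is admissible over $S$. This norm lies in $D_L(N_d)$ by Lemma \ref{lem:forms}(iii). Over a further neighbourhood, so does $\delta(\nu)$, by Lemma \ref{lem:factor}.
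\end{proof}

\begin{proposition}\label{prp:step}
Let $(a,z)$ be coordinates on $\Aff^2$, and let $\tilde S$ be a neighbourhood of $S\times\Aff^2$ with respect to $(Z\times\Aff^2)\cup\{z=0\}$. There is a neighbourhood $\Spec A_1$ of $S$ with the following property. Let $L\supseteq A_1[a]$ be a field, $\varphi$ a form over $L$, and $g\in L[z]$ a polynomial represented by $\varphi$ in every compositum of $L(z)$ and $k(\tilde S)$ over $k(S)(a,z)$. Then there are an extension $L'/L$ of odd degree and $z_0\in L'^\times$ with
$$g(z_0)\in D_{L'}(\varphi)\quad\text{and}\quad z_0^2-a\in(1-a)D_{L'}(N_d).$$
\end{proposition}
\begin{proof}
By Lemma \ref{lem:enlarge} we may add $S\times\{(1,1)\}$ to the closed set. Let $F=k(S)$, and let $y\in k(\tilde S)$ have separating characteristic polynomial $Q$. The substitution
$$a=1+\nu(z^2-1)$$
maps the unit square of the $(\nu,z)$-plane into that of the $(a,z)$-plane, and maps the line $z=1$ to the point $(1,1)$. It therefore turns $Q$ into a separating polynomial with the root $1$ along $z=0$ and $z=1$. We apply Lemma \ref{lem:cutoff} over $A[\nu]$, with $\chi$ vanishing at infinity to order greater than $\deg_zQ$. This gives $R=z(z-1)P(\nu,z)$ with $P$ admissible. Let $A_1$ be given by Lemma \ref{lem:witt} for $P$.

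In the original coordinates, the norm of $1-\chi y$ is $G/(z^2+d)^j$, where $G\in F(a)[z]$ is monic of degree $2j$ and
$$G=z(z-1)P\Big(\frac{a-1}{z^2-1},z\Big).$$
Since $P(1-a,0)\neq0$, the root $0$ of $G$ is simple. Hence $G$ has an irreducible factor $\varpi\neq z$ of odd degree and odd multiplicity. It does not divide $z^2+d$, as $F$ is real. So the norm has odd valuation at $\varpi$, and some place of $k(\tilde S)$ above $\varpi$ has odd residue degree. This is a point of odd degree on the smooth projective curve over $F(a)$ with function field $k(\tilde S)$.

The base change of this curve to $L$ has a point of odd degree above it. Let $L'$ be its residue field and $z_0\neq0$ the value of $z$. By Lemma \ref{lem:forms}(ii), $g(z_0)\in D_{L'}(\varphi)$. If $z_0^2=1$ we are done. Otherwise $\nu:=(a-1)/(z_0^2-1)$ satisfies $P(\nu,z_0)=0$. Then $a$ is algebraic over $A_1[\nu]$, so $\nu$ is transcendental over $A_1$, and
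\[(z_0^2-a)(1-a)=\nu(\nu-1)(z_0^2-1)^2\in D_{L'}(N_d).\qedhere\]
\end{proof}

\section{A quadratic form on the simplex}\label{sec:simplex}

Let $\Delta^n\subseteq\RR^{n+1}$ be the standard simplex, and write $A[\tau]$ for $A[\tau_0,\dots,\tau_n]/(\sum\tau_i-1)$. Given $d_1,\dots,d_n\in k_{>0}$, we consider the form
$$\psi_n:=\langle\tau_0\rangle\perp\tau_1N_{d_1}\perp\dots\perp\tau_nN_{d_n}.$$

\begin{theorem}\label{thm:simplex}
Let $(S,K,Z)$ be a marked variety. Let $R\in A[\tau][W]$ be monic, congruent modulo $I$ to a power of $W-1$, and without roots in $(-\infty,0]$ over $K\times\Delta^n$. Then there is a neighbourhood $\Spec A_1$ such that, in every field $L\supseteq A_1[\tau]$, every root of $R$ is represented by $\psi_n$.
\end{theorem}
\begin{proof}
We use induction on $n$, for all marked varieties at once. Let $C=A[\tau][W]/(R)$, let $w\in C$ be the class of $W$, and let $J=(\tau_0,\dots,\tau_{n-1})$. As $C/JC$ is finite and free over $A$, the elements $b\in C/JC$ with $wb^2=1$ are parametrized by an affine \'etale $S$-scheme. The principal branch of $w^{-1/2}$, applied by holomorphic functional calculus, gives a continuous section over $K$. Its Taylor series at $1$ gives a compatible section over $Z$, where $w-1$ is nilpotent. After replacing $S$ by a neighbourhood, we thus have $b\in C$ which induces this solution modulo $J$ and the Taylor series modulo $I$. Then
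$$\delta:=wb^2-1\in IC\cap JC=IJC.$$
If $n=0$, then $J=0$ and we are done.

Let $n\geq1$, and let $\tilde K$ be the compact set of complex points of $\Spec C$ over $K\times\Delta^n$. On the zero set of $IJ$ in $\tilde K$ we have $b=w^{-1/2}$. By Lemma \ref{lem:bishop} we can modify $b$ by an element of $IJC$ so that $|\delta|<\frac12$ on $\tilde K$.

Let $\tau'$ be the coordinates of $\Delta^{n-1}$, and let $C'$ be the base change of $C$ to $A[a,z][\tau']$ along
$$\tau_n=1-a,\qquad\tau_i=a\tau_i'\quad(i<n).$$
In $C'$ we have $\delta=a\delta_1$ with $\delta_1\in IC'$. Replacing $b$ by $b(1-\delta/2)$ multiplies $\delta$ and $\delta_1$ by $\delta(\delta-3)/4$, which has absolute value less than $\frac12$ on $\tilde K$. After finitely many such steps, $|\delta_1|<1$ over $K\times[0,1]^2\times\Delta^{n-1}$.

The characteristic polynomial of $1+z^2\delta_1\in C'$ now satisfies the hypotheses for $n-1$, over $S\times\Aff^2$ with the closed set $(Z\times\Aff^2)\cup\{z=0\}$. The induction hypothesis gives a neighbourhood $\tilde S$ of this marked variety. Let $A_1$ be given by Proposition \ref{prp:step} for $\tilde S$ and $d=d_n$.

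A root of $R$ in $L\supseteq A_1[\tau]$ defines homomorphisms $C\to L$ and $C'\to L(z)$, under which $\delta_1=\delta/a\in L$. In every compositum of $L(z)$ and $k(\tilde S)$, the form $\psi_{n-1}(\tau')$ represents $1+z^2\delta_1$. Take $L'$ and $z_0$ as in Proposition \ref{prp:step}. Then
$$z_0^2b^2w=a(1+z_0^2\delta_1)+(z_0^2-a)$$
is represented over $L'$ by $a\psi_{n-1}(\tau')\perp(1-a)N_{d_n}=\psi_n$. The image of $C$ in $L$ is a finite extension of $A[\tau]$, so it has a complex point in $\tilde K$. There $\delta\neq-1$, and so $b\neq0$ in $L$. We conclude by Lemma \ref{lem:forms}(i).
\end{proof}

\section{Approximate solutions}\label{sec:approx}

Let $q=\sum x_i^2$ be the sum of the squares of the coordinates on a projective space. We say that a form represents $q$ at a point if it represents $q/x_j^2$ over the residue field, where $x_j$ does not vanish there.

In this section $X$ is a smooth closed subvariety of that space, of pure dimension $n\geq1$, with $q\neq0$ on each component. We fix a linear form $\ell$ cutting out a smooth divisor $H\subseteq X$, and put $f=q/\ell^2$. We assume that
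$$\varphi=N_{d_0}\perp\dots\perp N_{d_n},\qquad d_0=d_1=1,\quad d_i\in k_{>0},$$
represents $q$ at all generic points of $H$. An {\bf $X$-field} is an extension of the function field of a component of $X$.

Given regular functions $r,s_0,\dots,s_n$ on an affine variety $U$, we write
$$t=(t_0,\dots,t_n):=(-r,\ s_0+s_1,\ s_2,\dots,s_n),\qquad T:=t_0+\dots+t_n.$$
We call these data an {\bf approximate solution} if
\begin{enumerate}
\item[(A1)] $t:U(\CC)\to\CC^{n+1}$ is proper, and $s_i=O(|t|)$ and $T=o(|t|)$ as $|t|\to\infty$;
\item[(A2)] for every $X$-field $L$ there are an extension $L'/L$ of odd degree and a point of $U(L')$, lying over the generic point of an $n$-dimensional component, at which $r\in fL'^{\times2}$ and $s_i\in D_{L'}(N_{d_i})$ for all $i$.
\end{enumerate}
If $T$ were zero, then $\varphi$ would represent $f$. By (A1), any $n$ of the $t_i$ define a finite morphism, and the {\bf bad set} $t^{-1}(\RR_{\geq0}^{n+1})\subseteq U(\CC)$ is compact. Our aim is to make it empty.

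\subsection{An isotropic form}
We begin with the form $\Phi(y,u_1,u_2)=\varphi(y)-u_1u_2$ on $V=k^{2n+4}$. It represents $q$ trivially, but we need a representation without real poles. For curves, a similar link between representations by an isotropic form and representations on a divisor appears in \cite[Theorem 1.2]{Ben25}.

Let $\Sigma$ be the compact manifold of real points of the cone over $X$ with $q=1$. A {\bf vector} is a tuple of homogeneous rational functions of degree $1$ on this cone. Boundedness and $O$-notation in the next lemma refer to a dense subset of $\Sigma$.

\begin{lemma}\label{lem:bounded}
There is a bounded vector $v$ with $\Phi(v)=q$, such that $X\dashrightarrow\PP(V)$ is generically finite on each component.
\end{lemma}
\begin{proof}
We may assume that $X$ is irreducible. Put $\eps(y)=\varphi(y)/q-1$. We first find a bounded vector $y$ with $\eps(y)=O(\ell)$, for which we may assume $\Sigma\neq\emptyset$.

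We claim that for bounded vectors $y,\eta$ there is a bounded $y'$ with $\eps(y')=O(\eps(y)\eps(\eta))$. Let $\eta'=g\eta+\eps(\eta)c(x)$, with $g\in\SO(\varphi)$ and $c$ a linear map, so that $\eps(\eta')=O(\eps(\eta))$. The closure of the graph of $(y,\eta)$ over $\Sigma$ is compact of dimension $n$. At each of its points the equation $\eta'=y$ imposes at least $2n+1$ conditions: on $c$ if $\eps(\eta)\neq0$, and on $g$ otherwise. So for general $(g,c)$ the function $\lambda=q\,\eps(y)/\varphi(\eta'-y)$ is bounded. Expanding the quadratic form shows that $y'=y+\lambda(\eta'-y)$ has $\eps(y')=\lambda\eps(\eta')$, which proves the claim.

Every local ring of the smooth variety $H$ is dominated by a valuation ring of its fraction field with the same residue field. By Lemma \ref{lem:forms}(ii), $\varphi$ therefore represents $q$ at every point of $H$. For a point with $q\neq0$, lift a representation to a vector $\eta$ on $X$ which is regular there. Replacing $\eta$ by $2q\eta/(q+\varphi(\eta))$ makes it bounded and does not change it at that point. By noetherian induction we get finitely many bounded $\eta_j$ such that at each point of $H(\RR)$ some $\eps(\eta_j)$ is regular and zero. Thus $\prod_j\eps(\eta_j)$ tends to $0$ with $\ell$. By \L ojasiewicz's inequality \cite[Corollary 2.6.7]{BCR98}, applied on the closure of its graph, some power of this product is $O(\ell)$. Repeated use of the claim now gives $y$.

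Let $c$ be a tuple of bounded rational functions on $X$ which includes a transcendence basis. Replacing $y$ by $y+\lambda\ell c$, for general $\lambda\in k$, preserves the estimate. By the Jacobian criterion, the entries of $y/\ell$ then generate a field of transcendence degree $n$. We take $v=(y,\ell,q\,\eps(y)/\ell)$.
\end{proof}

Let $\mathcal{B}\subseteq\PP(V)(\RR)$ be the set where $\Phi\leq0$. The image of $X$ may still meet $\mathcal{B}$, since non-real points can have real images. We remove such points by a moving argument, in the spirit of the use of linkage in \cite{Ben20}.

\begin{lemma}\label{lem:moving}
There is a closed subvariety $\bar U\subseteq\PP(V)$ of pure dimension $n$, with $\Phi\neq0$ on each component and $\bar U(\RR)\cap\mathcal{B}=\emptyset$, such that
\begin{enumerate}
\item[$(*)$] every $X$-field has an extension $L'$ of odd degree over which there is a point, lying over a generic point, with $\Phi\in fL'^{\times2}$.
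\end{enumerate}
\end{lemma}
\begin{proof}
Consider projective varieties $Y$ of pure dimension $n$ with a morphism $\mu:Y\to\PP(V)$, such that on each component $\mu$ is generically finite and $\Phi\neq0$, property $(*)$ holds, and the set $\Omega=\mu^{-1}(\mathcal{B})\subseteq Y(\CC)$ contains no real point. A resolution of singularities of the graph of the map in Lemma \ref{lem:bounded} is an example, because every real point of a smooth variety is a limit of general ones. It suffices to show that $\dim\Omega$ can be lowered if $\Omega\neq\emptyset$, since once $\Omega$ is empty we can take $\bar U=\mu(Y)$.

A plane in $V\otimes\RR$ must satisfy at least $2n+1$ conditions in order to meet a given line or plane non-trivially. So a general positive definite plane $\Pi\subseteq V$ has the following properties.
\begin{enumerate}
\item[(a)] If $[v]\in\mu(Y(\CC))$, then $\Pi\otimes\RR$ meets the real span of $\operatorname{Re}v$ and $\operatorname{Im}v$ only in $0$.
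\item[(b)] The set of $\xi\in\Omega$ with $\mu(\xi)\perp\Pi$ has dimension less than $\dim\Omega$.
\end{enumerate}
The group $\SO(\Pi)$ is open in $\PP^1$ and acts on $V=\Pi\oplus\Pi^\perp$. Let $\tilde Y\subseteq Y\times\PP^1\times\PP(V)$ be the closure of the graph of $(\xi,\zeta)\mapsto\zeta\mu(\xi)$, and let $\tilde\Omega\subseteq\tilde Y(\CC)$ be the preimage of $\mathcal{B}$ under the last projection.

Let $(\xi,\zeta,[v'])\in\tilde\Omega$, with $v'$ real, and write $\mu(\xi)=[v]$. The projections of $v$ and $v'$ to $\Pi^\perp$ are non-zero, by (a) and since $\Phi(v')\leq0$. The action preserves this projection and $\Phi$. So by passing to the limit we can scale $v$ such that $v-v'\in\Pi\otimes\CC$ and $\Phi(v)=\Phi(v')$. By (a), $v$ is real, and hence $\xi\in\Omega$. In particular $\tilde\Omega$ contains no real point. If $v\not\perp\Pi$, then $v'$ lies on the real orbit of $v$ and determines $\zeta$, so the fibre of $\tilde\Omega$ over $\xi$ has dimension at most $1$. If $v\perp\Pi$, then $v'=v$ and the fibre has dimension at most $2$. By (b), $\dim\tilde\Omega\leq\dim\Omega+1$.

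Let $Y_1\subseteq\tilde Y$ be the zero set of a general section of the very ample line bundle $\mathcal{O}(1,1,2)$, and let $\mu_1$ be the last projection. Vanishing at a non-real point imposes two conditions on a real section, so $\dim(Y_1(\CC)\cap\tilde\Omega)<\dim\Omega$. By Bertini's theorem, $Y_1$ cuts out an integral ample divisor on each geometric component of $\tilde Y$. An ample divisor meets every curve, so $\mu_1$ is generically finite on it. At its generic point $\zeta\in\SO(\Pi)$, so $\Phi$ is unchanged. Finally, the line bundle has odd degree on the generic fibres $\PP^1$ of $\tilde Y\to Y$, which gives $(*)$ for $Y_1$.
\end{proof}

\begin{proposition}\label{prp:start}
There is an approximate solution $U$ with open sets $O_0^+,\dots,O_n^+\subseteq U(\CC)$, such that $O_i^+$ is disjoint from its conjugate $O_i^-$, the function $s_i$ has no zero on $O_i^\pm$, and the sets $O_i^\pm$ cover the bad set.
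\end{proposition}
\begin{proof}
Write $y=(y_0,\dots,y_n)$ in pairs of coordinates, and put $r=\Phi$ and $s_i=N_{d_i}(y_i)$, so that $T=u_1u_2$. Geometrically, $\SO(\Phi)$ has two orbits on $\PP(V)$, the quadric $\Phi=0$ and its complement. By Kleiman's theorem \cite{Kle74}, a general translate of a subvariety of a homogeneous space meets a given subvariety in at most the expected dimension. We replace $\bar U$ by a general translate, which preserves the properties in Lemma \ref{lem:moving}.

For $E\subseteq\{0,\dots,n\}$, the equations $s_i=0$ $(i\in E)$ have codimension $|E|$ in both orbits, so they cut out on $\bar U$ a set of dimension at most $n-|E|$. The set $\{u_1=0,\,t=0\}$ has codimension $n$ in the quadric, which meets $\bar U$ in dimension $n-1$. So this set misses $\bar U$.

Let $U$ be the part of $\bar U$ in the affine chart $u_1=1$. For $v\in U(\CC)$ tending to infinity, $|t|$ has the exact order $|v|^2$, while $s_i=O(|v|^2)$ and $T=u_2=O(|v|)$. This gives (A1). No component of $\bar U$ lies in $u_1=0$, so $(*)$ gives (A2).

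At real points of $U$ we have $t_0<0$, so no bad point is real. The bad points with $s_i=0$ for $i\in E$ form a set of real dimension at most $n-|E|$, since $t$ maps them with finite fibres to the real points of a variety of that dimension. Let $\lambda_0,\dots,\lambda_n$ be general real linear forms on the chart. At a non-real point, asking $\lambda_i$ to be real for all $i\notin E$ imposes $n+1-|E|$ conditions. Hence the sets $O_i^\pm=\{s_i\neq0,\ \pm\operatorname{Im}\lambda_i>0\}$ cover the bad set.
\end{proof}

\subsection{Removing the bad set}

\begin{lemma}\label{lem:push}
Let $U$ be an approximate solution whose bad set is covered by open sets $O,O^+,O^-$. Suppose that $O$ is stable under conjugation, that $O^+$ and $O^-$ are disjoint and conjugate, and that $s_i$ has no zero on $O^\pm$. Then there are an approximate solution $U'$ and a morphism $U'\to U$, compatible with all of $r,s_0,\dots,s_n$ except $s_i$, which maps the bad set of $U'$ into $O$.
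\end{lemma}
\begin{proof}
Put $s=s_i$ and $d=d_i$, and let $t_j$ be the coordinate in which $s$ occurs. Let $s'$ be a new variable, and let $t',T'$ be the functions on $U\times\Aff^1$ obtained on replacing $s$ by $s'$. Thus $s'-s=t_j'-t_j=T'-T$. Put $\rho=1+|t|+|s'|$.

Let $G$ be the closed set of points of $U(\CC)\setminus O$ where $t_l\in\RR_{\geq0}$ for all $l\neq j$. On $G$, the function $t_j$ takes values in $\RR_{\geq0}$ only on a compact subset of $O^+\cup O^-$. The slit plane $\CC\setminus\RR_{\geq0}$ is homeomorphic to $\RR^2$. Tietze's theorem on $O^+$, followed by conjugation, therefore gives a continuous equivariant $\tilde t:G\to\CC\setminus\RR_{\geq0}$ which equals $t_j$ outside a compact subset of $O^+\cup O^-$. On $G\cap O^\pm$ we put
$$g=1+\frac{\tilde t-t_j}{s},\qquad\beta=\Big(\frac{g+1}2,\ \pm\frac{g-1}{2\sqrt{-d}}\Big),$$
and elsewhere $\beta=(1,0)$. Then $\beta$ is continuous and equivariant, and on
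$$\tilde G:=\{(\xi,s')\in G\times\CC\;|\;t_j'\in\RR_{\geq0}\}$$
the function $s'-sN_d(\beta)=t_j'-\tilde t$ has no zero. This non-vanishing persists if we cut off $\beta-(1,0)$ at sufficiently large values of $t_j'$, so that it has compact support in $\tilde G$.

On $\tilde G$ we have $T'\geq0$ and, by (A1), $\rho=O(1+T')$. So $(s'-sN_d(\beta))/(1+T')$ tends to $1$ at infinity, and $s/(1+T')$ is bounded. Hence $s'-sN_d(\beta)$ still has no zero on $\tilde G$ after a uniformly small change of $\beta$.

Let $\mathcal{I}$ consist of the functions $c/(1+T')^m$, where $c$ is regular on $U\times\Aff^1$ and $c=o(\rho^m)$ on $U(\CC)\times\CC$. Every regular $c$ occurs for large $m$, so the algebra $k+\mathcal{I}$ separates the points of the one-point compactification of $\tilde G$. It contains the real-valued functions $1/(1+T')$ and $t_l'/(1+T')^2$, whose common level sets are finite. By Lemma \ref{lem:bishop} we may assume that $\beta=B/(1+T')^m$, where $B=((1+T')^m+c_1,c_2)$ with $c_1,c_2$ regular and $o(\rho^m)$. Then
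$$P:=s'(1+T')^{2m}-sN_d(B)=T'^{\,2m+1}+o(\rho^{2m+1})$$
is monic of degree $2m+1$ in $s'$, and has no zero on $\tilde G$.

Let $U'$ be the zero set of $P$, with $s'$ in place of $s$. Its bad set misses $\tilde G$, and so lies over $O$. On $U'(\CC)$ we have $T'=o(\rho)$, hence $s'-s=o(\rho)$, and (A1) follows.

For (A2), take a point of $U(L')$ as given by (A2) for $U$, and view $P$ in $L'[s']$. We need a root of odd degree which is represented by $N_d$. If $s=0$ we take the root $0$. If $N_d$ is isotropic over $L'$, any root of odd degree will do. Otherwise, cancel from $P$ the square of the greatest common divisor of $(1+T')^m$ and the two entries of $B$. This leaves a polynomial $s'A_1^2-sN_d(B_1)$ of odd degree. At a root of odd degree, $N_d$ is still anisotropic, so $A_1\neq0$ and $s'=sN_d(B_1/A_1)$.
\end{proof}

\begin{proposition}\label{prp:empty}
There is an approximate solution with empty bad set.
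\end{proposition}
\begin{proof}
Starting from Proposition \ref{prp:start}, apply Lemma \ref{lem:push} for $i=0,\dots,n$ in turn, to the preimages of $O_i^\pm$ and of $\bigcup_{l>i}(O_l^+\cup O_l^-)$.
\end{proof}

\section{The Pythagoras number in finite transcendence degree}\label{sec:main}

From now on $k$ has exactly one real embedding. Such a field has odd degree over $\QQ$.

\begin{proposition}\label{prp:descent}
In the setting of Section \ref{sec:approx}, there are a finite extension $k'/k$ with exactly one real embedding and $d\in k'_{>0}$ such that $\varphi\perp N_d$ represents $f$ in every $X$-field containing $k'$.
\end{proposition}
\begin{proof}
Let $U$ be as in Proposition \ref{prp:empty}. On $U_0=\{T\neq0\}\subseteq U$ we put
$$\tau=\frac tT,\qquad w=-T,\qquad\omega=\frac{(w-1)^2}{4w}.$$
The proper map $t$ has no zero, so $|t|$ is bounded away from $0$. Wherever $\tau$ is bounded, $T$ is therefore bounded away from $0$, and $t$ is bounded by (A1). Thus $U_0$ is finite over $k[\tau]$.

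As the bad set is empty, $w$ avoids $(-\infty,0]$ on the compact preimage of $\Delta^n$, and so $\omega$ avoids $(-\infty,-1]$ there. Choose a rational number $\sigma>1$ such that $1+\sigma z\omega$ avoids $(-\infty,0]$ on this set, for all $z\in[0,1]$. The minimal polynomials of $\omega$ on the $n$-dimensional components of $U_0$ have coefficients in $k[\tau]$, and their roots over a point are values of $\omega$ on the fibre. So on these components $1+\sigma z\omega$ is a root of a polynomial to which Theorem \ref{thm:simplex} applies, for the marked variety $(\Aff^1,[0,1],\{0\})$. Let $E/k(z)$ be the function field of the resulting neighbourhood.

Apply Lemma \ref{lem:separating} to this neighbourhood, and then Lemma \ref{lem:cutoff} with $S=\Spec k$, $Z=\emptyset$ and the form $N_1$. We get an element $1-\chi y\in E$, integral over all real values of $z$, whose norm has exactly two real zeros. Both are simple; one is $0$, and the other, $z_0$, satisfies $\sigma z_0>1$. Hence $k'=k(z_0)$ has exactly one real embedding, and $E$ has a place above $z_0$ with residue field $k'$. Put $d=\sigma z_0-1>0$.

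Let $L\supseteq k'$ be an $X$-field, and evaluate all functions at a point of $U(L')$ as in (A2). By Lemma \ref{lem:forms}(i) it suffices to represent $r$ over $L'$. If $T=0$, then $r\in D_{L'}(\varphi)$. Otherwise $k[\tau]\subseteq L'$, and $\psi_n$ represents $1+\sigma z\omega$ in every compositum of $L'(z)$ and $E$. Specializing at the place above $z_0$ shows that $\psi_n$ represents $1+(1+d)\omega$ over $L'$. Therefore the form
$$T\psi_n=\langle-r\rangle\perp(s_0+s_1)N_1\perp s_2N_{d_2}\perp\dots\perp s_nN_{d_n}$$
represents
$$-w\big(1+(1+d)\omega\big)=-N_d\Big(\frac{w+1}2,\frac{w-1}2\Big).$$
Since $s_i\in D_{L'}(N_{d_i})$ and $d_0=d_1=1$, this is an equation
$$rc^2=\varphi(\eta)+N_d\Big(\frac{w+1}2,\frac{w-1}2\Big)$$
with $c\in L'$ and $\eta\in L'^{\,2n+2}$. Either $c\neq0$, or $\varphi\perp N_d$ is isotropic. In both cases it represents $r$.
\end{proof}

\begin{proposition}\label{prp:induction}
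Let $X$ be a smooth closed subvariety of a projective space over $k$, of pure dimension $n\geq0$, with $q\neq0$ on each component. There are a finite extension $k'/k$ with exactly one real embedding and $d_2,\dots,d_{n+1}\in k'_{>0}$ such that
$$N_1\perp N_1\perp N_{d_2}\perp\dots\perp N_{d_{n+1}}$$
represents $q$ at all generic points of $X_{k'}$.
\end{proposition}
\begin{proof}
For $n=0$ this is Theorem \ref{thm:siegel}. For $n\geq1$, a general hyperplane section $H$ satisfies the same hypotheses. By induction, after extending $k$ we are in the setting of Section \ref{sec:approx}, and Proposition \ref{prp:descent} applies.
\end{proof}

\begin{theorem}\label{thm:main.2}
Let $F$ have transcendence degree $n$ over $\QQ$. Let $\psi$ be a totally positive definite form of dimension at least $2n+7$ over a number field $k_0\subseteq F$. Then $\psi$ represents every sum of squares in $F$.
\end{theorem}
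\begin{proof}
Let $f=\sum g_i^2\neq0$. We may assume that $F$ is generated over $k_0$ by the $g_i$. Choose a smooth projective $\QQ$-variety $X$ with function field $F$ on which the $g_i$ define a morphism to projective space. Let $z_j$ be the coordinates of a projective embedding of $X$, scaled so that $\sum z_j^2\neq0$. The products $g_iz_jz_l$ define another embedding, for which $q=f\cdot(\sum z_j^2)^2$.

Proposition \ref{prp:induction}, with $k=\QQ$, gives a number field $k'$ of odd degree and a totally positive definite form $\varphi$ over $k'$, of dimension at most $2n+4$, which represents $f$ in every compositum $Fk'$. We choose a compositum of odd degree over $F$.

By the Hasse--Minkowski theorem, a totally positive definite form of dimension at least $4$ over a number field represents every totally positive element. Applying this repeatedly shows that $\varphi$ is a subform of $\psi$ over $k_0k'$. So $\psi$ represents $f$ over $Fk'$, and hence over $F$ by Lemma \ref{lem:forms}(i).
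\end{proof}

Theorem \ref{thm:main.1} is the case $\psi=\langle1,\dots,1\rangle$.

\begin{corollary}
Every polynomial in $\QQ[X_1,\dots,X_n]$ which is non-negative on $\QQ^n$ is a sum of $2n+7$ squares in $\QQ(X_1,\dots,X_n)$, and
$$n+4\leq\pi(\QQ(X_1,\dots,X_n))\leq2n+7.$$
\end{corollary}
\begin{proof}
Such a polynomial is a sum of squares in $\QQ(X_1,\dots,X_n)$ by \cite{Art27}. The lower bound follows from $\pi(\QQ)=4$ and Cassels' inequality $\pi(F(X))\geq\pi(F)+1$ for real fields $F$ \cite{Cas64}.
\end{proof}

Becher and Zaninelli \cite[\S1]{BZ} point out that the known fields with finite Pythagoras number not of the form $2^j$ or $2^j+1$ all arise from infinite towers of function fields.

\begin{corollary}\label{cor:values}
The numbers $\pi(\QQ(X_1,\dots,X_n))$ form a set of lower density at least $\frac12$. In particular, infinitely many of them are neither of the form $2^j$ nor $2^j+1$.
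\end{corollary}
\begin{proof}
The sequence is strictly increasing, and its $n$-th term is at most $2n+7$.
\end{proof}

\begin{remark}
We do not claim that $2n+7$ is the exact value; for $n\leq2$ the bounds quoted in the introduction are smaller. Our arguments concern the real place, and leave open the question of \cite{ADF20} whether the $p$-Pythagoras number of $\QQ(X_1,X_2,\dots)$ is infinite.
\end{remark}

\end{document}
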